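\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\Z{{\mathbb Z}}
\def\I{{\mathcal I}}
\def\cA{{\mathcal A}}
\def\eps{\varepsilon}
\def\lr{\leftrightarrow}

\title{The conductivity of every i.i.d.\ resistor network\\ in high dimensions, up to a constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give the edges of $\Z^d$, $d\geq 11$, i.i.d.\ conductances with values in $[0,\infty]$. Assume only that the conducting edges are supercritical and the perfectly conducting edges are subcritical. We give an explicit formula for the effective conductance across a large cube, accurate up to a factor that depends on $d$ and not on the law. No moment or ellipticity assumption is made. Special cases are the near-critical scaling law for two-phase mixtures, the logarithmic divergence for superconducting mixtures, the prefactor in critical path analysis, and the non-universal conductivity exponents of singular laws. The lower bound comes from embedding a branching random network in the lattice.

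\smallskip
\noindent{\bf AMS Classification Numbers.} 60K35, 60K37, 60J80, 82B43.
\end{abstract}

\section{Introduction}

Between two sets of vertices, a graph whose edges carry conductances $c(e)$ acts like a single resistor. Estimating this resistor when the $c(e)$ are independent is the basic problem of conduction in disordered media. It also governs the associated reversible random walk, as explained in \cite{LP}.

On a tree, the series and parallel laws give a recursion. Addario-Berry, Broutin and Lugosi \cite{ABL} used it to find the resistance growth of a critically weighted binary tree, and Chen, Hu and Lin \cite{CHL} did so for Galton--Watson trees. On $\Z^d$ there is no such recursion. Under standard assumptions, the conductance across a cube of side $n$ is asymptotic to $\sigma n^{d-2}$; see \cite{JKO}, and \cite{GK,CC} for earlier bounds. But the conductivity $\sigma$ is defined by a variational problem, and the classical bounds on it, the harmonic and arithmetic means of $c(e)$, can be wrong by an arbitrary factor.

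How $\sigma$ depends on the law of $c(e)$ has been studied in physics one family of laws at a time. Above six dimensions, a diluted network should have $\sigma\approx(p-p_c)^3$ near the percolation threshold \cite{dG}. For a mixture of two conductors there is a scaling theory, in which the superconducting exponent has mean-field value $0$ \cite{ES,Str,Ste}. Laws with much mass near zero should change the exponent $3$ \cite{KS,Str2}. For very broad laws, critical path analysis \cite{AHL} predicts that $\sigma$ is the conductance at the quantile $p_c$, times a power of the disorder strength \cite{LD}. The exponent of the diluted network in high dimensions was recently established by Gu, Hutchcroft and Li \cite{GHL}, and theirs is the closest earlier work.

In this paper we treat all laws at once. Fix $d\geq11$, and let $p_c$ be the critical probability of nearest-neighbor bond percolation on $\Z^d$. Any law on $[0,\infty]$ can be realized as
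\[
c(e)=g(U_e),
\]
where $g\colon[0,1]\to[0,\infty]$ is nonincreasing and the $U_e$ are i.i.d.\ uniform on $[0,1]$. We assume that
\begin{equation}\label{eq:hyp}
\P(c(e)=\infty)<p_c<\P(c(e)>0).
\end{equation}
Let $C_n$ be the effective conductance of the cube $B_n=\{0,\dots,n\}^d$ between its faces $\{z_1=0\}$ and $\{z_1=n\}$. For $x>0$, define
\[
\Phi(x)=\int_{p_c}^1\Big(1\wedge\sqrt{\frac{g(u)}{x}}\,\Big)\,du,\qquad
\Psi(x)=\int_0^{p_c}\Big(1\wedge\frac{x}{g(u)}\Big)\,du .
\]
There is a unique $x_*\in(0,\infty)$ with $\Phi(x_*)=\Psi(x_*)$. We set
\[
\I=\int_0^{x_*}\Phi(x)^2\,dx .
\]

\begin{theorem}\label{thm:main}
For each $d\geq11$ there is a constant $A=A(d)$ such that, for every law satisfying \eqref{eq:hyp},
\[
\lim_{n\to\infty}\P\big(A^{-1}\,\I\leq n^{2-d}\,C_n\leq A\,\I\big)=1 .
\]
\end{theorem}

We abbreviate a statement of this form as $\sigma\asymp\I$. In particular, whenever $n^{2-d}C_n$ converges to a constant $\sigma$, that constant lies between $\I/A$ and $A\I$. The theorem does not identify a sharp constant, and our proof of the lower bound uses $d>10$ beyond the known percolation estimates.

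Heuristically, $\Psi(x)$ is the density of edges of the critical clusters that fail to carry conductance $x$. For $x<x_*$, $\Phi(x)$ is the probability that a vertex has conductance at least $x$ to infinity. The square root arises because many poor edges in parallel can replace a good one, and this happens again at every lower level of conductance.

As $A$ does not depend on the law, the theorem gives sharp exponents and logarithmic corrections along any family of laws. The implied constants below depend only on $d$, and in Corollary \ref{cor:ks} also on $\gamma$.

\begin{corollary}\label{cor:two}
Let $c(e)=1$ with probability $p$, and $c(e)=h$ otherwise. For small $|p-p_c|$ and small $h\geq 0$, with $p>p_c$ if $h=0$,
\[
\sigma\asymp (p-p_c)_+^3+h\log\frac1{|p-p_c|+h}.
\]
If instead $c(e)=\infty$ with probability $p$, and $c(e)=1$ otherwise, then $\sigma\asymp\log\frac1{p_c-p}$ as $p\uparrow p_c$.
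\end{corollary}

The case $h=0$ is the setting of \cite{GHL}, and we claim no novelty for it. Our proof does not use that paper.

\begin{corollary}\label{cor:ahl}
If $c(e)=e^{-sU_e}$ with $s\geq1$, then $\sigma\asymp s^{-2}e^{-sp_c}$.
\end{corollary}

\begin{corollary}\label{cor:ks}
Fix $\gamma>0$. With probability $p_c+\eps$, let $c(e)$ have distribution function $y^\gamma$ on $[0,1]$, and otherwise let $c(e)=0$. As $\eps\downarrow0$,
\[
\sigma\asymp\eps^3\ \ (\gamma>1),\qquad
\sigma\asymp\frac{\eps^3}{\log(1/\eps)}\ \ (\gamma=1),\qquad
\sigma\asymp\eps^{2+1/\gamma}\ \ (\gamma<1).
\]
\end{corollary}

For the upper bound in Theorem \ref{thm:main}, we construct a random metric of small energy in which every crossing is long. For the lower bound, we grow branching processes whose individuals are nearly critical clusters, joined by poor edges, and we let their last generations meet. Several of the tools are classical: tree-graph bounds \cite{AN}, the smallness of the open triangle diagram \cite{BA}, size-biased spines \cite{LPP}, a union bound over partitions in the manner of Ajtai, Koml\'os and Szemer\'edi \cite{AKS}, and the use of disjoint crossings to bound conductance \cite{GK,CC}.

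Section \ref{sec:prelim} collects the facts we need about networks and critical percolation. Section \ref{sec:upper} proves the upper bound. In Section \ref{sec:forest} we reduce the lower bound to a statement at one scale and construct the branching network. We estimate its moments in Section \ref{sec:link} and finish the proof in Section \ref{sec:lower}. The corollaries are derived in Section \ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

The symbols $\lesssim$, $\gtrsim$, $\asymp$ hide constants that depend only on $d$. We write $|z|$ for the supremum norm, $\Lambda_r=\{z\in\Z^d:|z|\leq r\}$, and
\[
H_a(z)=(1\vee|z|)^{a-d}.
\]
We will often use that $H_a*H_{a'}\lesssim H_{a+a'}$ for fixed $a,a'>0$ with $a+a'<d$.

A \emph{potential} is a function $f$ on $B_n$ equal to $0$ on $\{z_1=0\}$ and to $1$ on $\{z_1=n\}$. By Dirichlet's principle, $C_n$ is the infimum over potentials of $\mathcal E(f)=\sum_ec(e)|\nabla f(e)|^2$, where $\infty\cdot0=0$. By Thomson's principle, $1/C_n$ is a nondecreasing concave function of the resistances $1/c(e)$.

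The functions $\Phi$ and $\Psi$ are continuous and positive by \eqref{eq:hyp}. Moreover, $\Phi$ is nonincreasing, while $\Psi$ and
\[
S(x):=\sqrt x\,\Phi(x)=\int_{p_c}^1\sqrt{g(u)\wedge x}\,du
\]
are nondecreasing. For $x\leq g(p_c)$ the function $\Psi$ is linear, and for $x\geq g(p_c)$ the function $S$ is constant. Hence
\begin{equation}\label{eq:ratio}
\frac{\Psi(ax)}{\Phi(ax)}\geq\sqrt a\,\frac{\Psi(x)}{\Phi(x)}
\quad\text{and}\quad
\int_0^{ax}\Phi^2\leq a\int_0^x\Phi^2\qquad(a\geq1).
\end{equation}
In particular $x_*$ exists and is unique.

Let $\P_p$ denote Bernoulli bond percolation, and let $\tau(z)=\P_{p_c}(0\lr z)$. The following results are known for $d\geq11$.
\begin{itemize}
\item[(P1)] $\tau\lesssim H_2$ \cite{Hara,FH}.
\item[(P2)] $\P_{p_c}(y\lr y'\text{ in }\Lambda_{2r})\gtrsim H_2(y-y')$ for $y,y'\in\Lambda_r$ \cite[Theorem 2]{CH}.
\item[(P3)] At $p_c$, the cluster of $0$ has at least $k$ vertices with probability $\lesssim k^{-1/2}$ \cite{BA,FH}.
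\item[(P4)] There is $a_0=a_0(d)>0$ such that $\P_p(0\lr\partial\Lambda_r)\lesssim r^{-2}e^{-a_0r\sqrt{p_c-p}}$ for $p\leq p_c$ and $r\geq1$ \cite{KN}, \cite[Theorem 1.2]{HMS}.
\end{itemize}
We also use the BK inequality, its extension to all events (BKR) \cite{Reimer}, and the tree-graph bounds \cite{AN}.

\begin{lemma}\label{lem:near}
There is $\kappa_0=\kappa_0(d)>0$ such that, if $r\geq1$ and $|p-p_c|\leq\kappa_0r^{-2}$, then {\rm(P2)} holds with $p$ in place of $p_c$, and
\[
\sum_z\P_p(0\lr z\text{ in }\Lambda_{2r})\lesssim r^2,\qquad \P_p(0\lr\partial\Lambda_r)\lesssim r^{-2}.
\]
\end{lemma}

\begin{proof}
For $p<p_c$, Russo's formula and BK show that the probability in (P2) decreases by $\lesssim(p_c-p)H_4(y-y')\lesssim\kappa_0H_2(y-y')$. For $p>p_c$, add to the critical configuration independent edges of density $\lesssim\kappa_0r^{-2}$, and cut self-avoiding open paths from $0$ in $\Lambda_{2r}$ at these edges. By BK and (P1), the expected number of possible endpoints of the $l$-th added edge is at most $(A_0\kappa_0)^l$, with $A_0=A_0(d)$. This gives the first bound. If the path reaches distance $r$, then for some $l\geq0$ the critical piece after the $l$-th added edge travels at least $2^{-l-1}r-1$. By (P4), this has probability $\lesssim\sum_l(4A_0\kappa_0)^lr^{-2}$.
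\end{proof}

\section{Upper bound on the conductance}\label{sec:upper}

In this section $x=4x_*$ and $\eps=\Phi(x)$, so that $2\eps\leq\Psi(x)\leq p_c$ by \eqref{eq:ratio}.

\begin{lemma}
It suffices to prove the upper bound $A\I$ for the network with conductances
\[
\bar c(e)=\begin{cases}\infty& \text{if }U_e\leq p_c-\eps,\\ x&\text{if }p_c-\eps<U_e\leq p_c,\\ g(U_e)\wedge x&\text{if }U_e>p_c.\end{cases}
\]
\end{lemma}

\begin{proof}
Modify the edges independently. If $U_e\leq p_c$, put $c'(e)=x$ with probability $1\wedge(x/c(e))$, and $c'(e)=\infty$ otherwise. If $U_e>p_c$, put $c'(e)=\infty$ when $c(e)>x$, and $c'(e)=c(e)$ otherwise. Given $U$, the mean resistance of each edge has not increased. By concavity and Markov's inequality, the new effective conductance is at least $C_n/2$ with conditional probability at least $1/2$. Finally, $\P(c'(e)=\infty)\leq p_c-\Psi(x)+\Phi(x)\leq p_c-\eps$, so $\bar c$ stochastically dominates $c'$.
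\end{proof}

Delete the edges with $\bar c(e)=0$. Let $\kappa\leq\kappa_0$ be a small constant depending only on $d$. The \emph{level} of $a\in(0,x]$ is the largest integer $i\geq0$ with $16^i\Phi(a)\leq\kappa$, or $0$ if there is none. It is nondecreasing in $a$. Let $J$ be the level of $x$. The level of an edge is that of its conductance, and infinite edges have level $J+1$. Since $\Phi(g(u)\wedge x)\geq u-p_c$ whenever $u>p_c$ and $g(u)>0$, we have for $1\leq i\leq J$
\begin{equation}\label{eq:levels}
\P(e\text{ has level}\geq i)\leq p_c+\kappa16^{-i},\qquad t_i:=\P(e\text{ has level }i)\leq2\kappa16^{-i}.
\end{equation}
We define $t_0$ in the same way.

For $i\leq J$, an \emph{$i$-arm} is a path of edges of level at least $i$ that reaches distance $4^i$ from its starting point. A self-avoiding path is \emph{$i$-admissible} if it is a concatenation $\gamma_i\gamma_{i+1}\cdots\gamma_{J+1}$ of possibly empty paths, where all edges of $\gamma_k$ have level at least $k$, and where for $k\leq J$ a nonempty $\gamma_k$ has diameter at most $2\cdot4^k$ and ends with an edge of level $k$.

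Let $e=\{y',y\}$ have level $i\leq J$. Define $\rho(y',y)$ as the largest $r\geq4^i$ for which there are two edge-disjoint paths avoiding $e$ as follows. The first is an $i$-arm from $y'$. The second starts at $y$, and either it is $i$-admissible and ends at distance $r$ from $y$, or it is an $i$-arm and $r=4^i$. If there is no such $r$, or if $e$ is infinite, put $\rho(y',y)=0$. Set $\rho(e)=2\rho(y',y)+2\rho(y,y')$.

\begin{lemma}\label{lem:long}
With probability tending to $1$, every path in $B_n$ between the two faces has $\rho$-length at least $n/2$.
\end{lemma}

\begin{proof}
We may take the path to be self-avoiding. Call one of its edges, of level $i\leq J$, a \emph{cut} if the two parts of the path leaving that edge both begin with an $i$-arm. Removing the cuts splits the path into segments.

We peel a segment from both ends, for $k=0,\dots,J$ in turn. Before step $k$, the remaining middle part has only edges of level at least $k$. An edge of level $k$ in it is not a cut. So on at least one side, left or right, the middle part stays at distance less than $4^k$ from the corresponding endpoint of that edge. Let $\gamma_k$ be the initial portion up to and including the last level-$k$ edge for which this holds on the left. Let $\gamma_k'$ be the shortest final portion containing the other level-$k$ edges, read backwards. Both have diameter at most $2\cdot4^k$, and we remove them. After step $J$, a path $\gamma_{J+1}$ of infinite edges remains.

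Suppose that the segment follows a cut $(y',y)$ of level $i$. Then $\gamma_k$ is empty for $k<i$, since the first nonempty one would reach an edge of level less than $i$ before distance $4^i$. So $\gamma_i\cdots\gamma_{J+1}$ is $i$-admissible, and its displacement is at most $\rho(y',y)$. The same argument applies to the $\gamma_k'$ if the segment precedes a cut. Each cut also satisfies $\rho(y',y)\geq1$, which pays for the edge itself.

Only the two ends of the path remain unpaid. Each has displacement at most $4^{J+1}$ plus the largest diameter of a cluster of infinite edges meeting $B_n$. By (P4), this is $o(n)$ in probability.
\end{proof}

\begin{lemma}\label{lem:energy}
We have $\E[\bar c(e)\rho(e)^2]\lesssim\I$.
\end{lemma}

\begin{proof}
By \eqref{eq:levels}, Lemma \ref{lem:near} and BKR, the expected number of possible endpoints of the part $\gamma_i\cdots\gamma_{j-1}$ of an $i$-admissible path from $y$ is at most
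\[
Z_{i,j}=\prod_{k=i}^{j-1}(1+A_116^kt_k),
\]
where $A_1=A_1(d)$ does not depend on $\kappa$. These endpoints are within distance $4^j$ of $y$. If the path ends at distance at least $2\cdot4^j$, with $j\leq J$, the rest of it therefore begins with a $j$-arm. Given that $e$ has level $i$, BKR yields
\[
\P(\rho(y',y)>0)\lesssim16^{-2i},\qquad
\P(\rho(y',y)\geq2\cdot4^j)\lesssim16^{-i}Z_{i,j}16^{-j}\quad(i\leq j\leq J).
\]
For $r\geq2\cdot4^{J+1}$, (P4) gives in the same way $\P(\rho(y',y)\geq r)\lesssim16^{-i}Z_{i,J}\,r^{-2}e^{-a_0r\sqrt\eps/2}$. Note that $16^{J+1}\eps>\kappa$, and that $16^{i+1}\Phi(a)>\kappa$ when $a$ has level $i$. Thus, for such $a$,
\begin{equation}\label{eq:rho}
\E[\rho(e)^2\mid\bar c(e)=a]\lesssim\Phi(a)\sum_{j=i}^JZ_{i,j}.
\end{equation}

Let $y_j$ be the supremum of the points of $(0,x]$ of level at most $j$; we only consider those $j\leq J$ for which such points exist. Put $S_0(y)=\int_{p_c}^1\sqrt{g(u)}\,{\bf1}_{\{g(u)\leq y\}}du\leq S(y)$. Then
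\[
\sum_{k=i+1}^{j-1}16^kt_k\leq\kappa\int_{(a,y_j]}\frac{dS_0(y)}{S(y)}
\leq\kappa\int_0^{S(y_j)}\frac{ds}{s\vee S(a)}=\kappa\Big(1+\log\frac{S(y_j)}{S(a)}\Big).
\]
Choose $\kappa\leq1/A_1$. Since also $16^it_i\lesssim1$, we get $Z_{i,j}\lesssim S(y_j)/S(a)$. Now $a\Phi(a)/S(a)=\sqrt a$, so \eqref{eq:rho} gives
\[
\E[\bar c(e)\rho(e)^2]\lesssim\sum_jS(y_j)\,\E\big[\sqrt{\bar c(e)}\,;\,\bar c(e)\leq y_j\big]\leq2\sum_jS(y_j)^2 .
\]
The factor $2$ accounts for the added atom at $x$, which contributes $\eps\sqrt x=S(x)$.

We have $S(y)^2\leq2\int_{y/2}^y\Phi^2$. For $j<J$ we have $\Phi(y_j)=\kappa16^{-j-1}$, and so $y_{j-1}\leq y_j/256$ by monotonicity of $S$. The last sum is therefore $\lesssim\int_0^x\Phi^2\leq4\I$.
\end{proof}

\noindent{\it Proof of the upper bound in Theorem \ref{thm:main}.}
Let $f$ be $2/n$ times the $\rho$-distance in $B_n$ from $\{z_1=0\}$, truncated at $1$. On the event of Lemma \ref{lem:long}, $f$ is a potential with energy at most $4n^{-2}\sum_e\bar c(e)\rho(e)^2$. Lemma \ref{lem:energy} and the ergodic theorem finish the proof. \hfill$\Box$

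\section{A branching random network inside the lattice}\label{sec:forest}

The lower bound is a sum of contributions from different levels of conductance. Each is supplied by the following statement.

\begin{proposition}\label{prop:scale}
There is $\kappa_1=\kappa_1(d)\in(0,1)$ with the following property. Suppose that $\Psi(x)\leq\kappa_1\Phi(x)$, and write $\eps=\Phi(x)$. With probability tending to $1$, there are nonnegative functions $\theta_0,\theta_1,\dots$ on the edges of $B_n$ of positive conductance such that
\begin{gather}
\sum_{k\geq0}\sum_e\theta_k(e)|\nabla f(e)|\gtrsim x\eps^2n^{d-1}\quad\text{for every potential }f,\label{eq:t1}\\
\sum_e\theta_0(e)^2/c(e)\lesssim x\eps\Psi(x)\,n^d,\label{eq:t2}\\
\theta_k(e)\lesssim2^{-k}\eps^{-1/2}c(e)\quad\text{and}\quad\sum_e\theta_k(e)\lesssim x\eps^{5/2}n^d\qquad(k\geq1).\label{eq:t3}
\end{gather}
\end{proposition}

\noindent{\it Proof of the lower bound in Theorem \ref{thm:main}.}
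Put $x_0=\kappa_1^2x_*$. Choose $x_j$ with $\eps_j:=\Phi(x_j)=4^j\Phi(x_0)$, for the finitely many $j\geq0$ for which this is possible. By \eqref{eq:ratio}, $\Psi(x_j)\leq4^{-j}\kappa_1\eps_j$, and
\[
\Sigma:=\sum_jx_j\eps_j^2\geq\frac1{16}\int_0^{x_0}\Phi^2\gtrsim\I .
\]
Let $\theta_k^j$ be the functions given by the proposition at $x_j$. Then $\sum_e(\theta_0^j)^2/c\lesssim4^{-j}\Sigma n^d$. For $k\geq1$, \eqref{eq:t3} gives
\[
\sum_e\frac1c\Big(\sum_j\theta_k^j\Big)^2\leq2\sum_e\sum_j\theta_k^j\sum_{j'\geq j}\frac{\theta_k^{j'}}c
\lesssim2^{-k}\sum_j\eps_j^{-1/2}\sum_e\theta_k^j\lesssim2^{-k}\Sigma n^d .
\]
Add the inequalities \eqref{eq:t1} over $j$, and apply Cauchy--Schwarz to each $\theta_0^j$ and to each $\sum_j\theta_k^j$. We obtain $\Sigma n^{d-1}\lesssim(\mathcal E(f)\,\Sigma n^d)^{1/2}$ for every potential $f$. Hence $C_n\gtrsim\Sigma n^{d-2}$. \hfill$\Box$

\medskip
We now fix $x$ as in Proposition \ref{prop:scale}. The construction uses a large integer $b$, a small $\beta>0$, a large $\lambda$, and finally a small $\kappa_1$. They are chosen in this order and ultimately depend only on $d$. Until they are fixed at the end of Section \ref{sec:lower}, the constants in $\lesssim$ do not depend on them. We write $D_k$ for any quantity bounded by $D^{k+1}$, where $D$ depends on $d,b,\beta$ but not on $\lambda$. Set
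\[
L=\lambda^6\eps^{-1/2},\qquad m=\lambda^{-8}x\eps^2,\qquad q=\big|\{u\leq p_c:g(u)\geq x\}\big|,\qquad b_k=kb .
\]
By the definition of $\Psi$,
\begin{equation}\label{eq:q}
0\leq p_c-q\leq\Psi(x)\leq\kappa_1\lambda^{12}L^{-2},\qquad\int_0^q\frac{du}{g(u)}\leq\frac{\Psi(x)}x .
\end{equation}
For small $\kappa_1$, we have $q\geq p_c/2$, and Lemma \ref{lem:near} applies at $q$ for all $r\leq L$. A \emph{cluster of radius $\ell$ with seed $o$} will mean an independent copy of the cluster of $o$ for $q$-percolation in $o+\Lambda_\ell$. Its mean size $\chi(\ell)$ satisfies $\chi(\ell)\asymp\ell^2$ for $1\leq\ell\leq L$.

\subsection*{Scales}

The next lemma distributes the edges with $U_e>p_c$ among $N$ generations.

\begin{lemma}\label{lem:scales}
For large $\lambda$ there are $N\geq1$, numbers $\lambda_1,\dots,\lambda_N$, disjoint intervals $I_1<\dots<I_N$ in $(p_c,1]$, and a nonincreasing function $M\geq1$ on their union, such that:
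\begin{itemize}
\item[(i)] $\lambda^{1.1^{k-1}}\leq\lambda_k\leq\lambda^{1.1^k}$, and $\lambda_{k-1}\leq\lambda_k\leq\lambda_{k-1}^{5/4}$ for $k\geq2$;
\item[(ii)] $mM(u)^4\leq g(u)$ and $M(u)\leq L\lambda_k^{-10/3}$ for $u\in I_k$;
\item[(iii)] $\int_{I_k}M^2\geq\lambda^{7/2}/D_k$;
\item[(iv)] on $I_N$, the function $M$ equals the constant $M_*=L\lambda_N^{-10/3}$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with $M(u)=((g(u)\wedge x)/m)^{1/4}$ and $\lambda_k=\lambda^{1.1^{k-1}}$. Then $M\leq L\lambda^{-4}$ and $\int_{p_c}^1M^2=S(x)/\sqrt m=\lambda^4$. The set $\{M<1\}$ contributes at most $1$ to this integral. So there are points $p_c=u_0<u_1<\cdots$, with $M(u_k)\geq1$, such that $M^2$ has integral $2^{-k-1}\lambda^4$ over $I_k=(u_{k-1},u_k]$. Let $N$ be the least $k\geq1$ with $M(u_k)>L\lambda_{k+1}^{-10/3}$. Then (ii) holds for $k\leq N$.

On $I_N$, the ratio $L/M$ lies between $\lambda_N^{10/3}$ and $\lambda_{N+1}^{10/3}$, so it meets $\lesssim1.1^N\log\lambda$ dyadic ranges. Replace $I_N$ by the subinterval corresponding to the range that contributes most to $\int M^2$. On it, replace $M$ by its infimum $M_*$, and redefine $\lambda_N=(L/M_*)^{3/10}$. All four properties now hold.
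\end{proof}

By (i), any given $D_k$ is at most $\lambda_k^{0.01}$ for all $k\geq1$ once $\lambda$ is large. Put $\lambda_0=1$, $\lambda_{N+1}=\lambda_N$, $I_{N+1}=I_N$, and
\[
G_k=4^k\lambda_k^4\quad(0\leq k\leq N),\qquad\ell=\lambda_NM_*,\qquad t=M_*^{-2}\lambda_N^{-1}.
\]

\subsection*{The forest}

We first construct a forest whose parts do not interact. Vertices of different clusters count as different even when they occupy the same site. The construction makes two kinds of queries about edges, and every query receives a fresh independent answer. A \emph{strong} query is answered by a Bernoulli$(q)$ variable; clusters are explored with such queries. A \emph{weak} query is answered by a uniform variable on $(q,1]$.

Independently, each site is the seed of an \emph{anchor} with probability $\beta^2L^{-4}$, and the seed of a \emph{probe} with probability $\beta L^{-4}$. Each anchor and each probe is a tree of clusters. Its generation $0$, the \emph{root}, is a cluster of radius $L$ with that seed.

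For $1\leq k\leq N$, each vertex $y$ of each cluster $K$ of generation $k-1$ makes an \emph{attempt} with probability $\alpha_k$, independently. Let $y^*$ be the last of the sites $y,y+e_1,\dots,y+(b_k-1)e_1$ that lies in $K$. The \emph{connector} of the attempt is the straight path from $y^*$ to $y+b_ke_1$. We make a weak query about its first edge, called its weak edge, with answer $u$. We make strong queries about its other edges. The attempt succeeds if $u\in I_k$, all strong answers are $1$, and an extra coin shows heads. The coin is biased so that the last two conditions together have probability $q^{b_k}$. Thus the success probability does not depend on $K$. A successful attempt produces a child of $K$ of \emph{type} $u$: a cluster of generation $k$, with radius $\lambda_kM(u)$ and seed $y+b_ke_1$.

Clusters of generation $N$ are \emph{leaves}; they have radius $\ell$. The vertices of anchor leaves make one more round of attempts, with $k=N+1$. A success then produces no cluster, but a \emph{port} at $y+b_{N+1}e_1$.

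We choose $\alpha_1,\dots,\alpha_N$ so that a root vertex has on average $G_k$ descendant vertices in generation $k$, that is,
\[
\frac{\alpha_kq^{b_k}}{1-q}\int_{I_k}\chi(\lambda_kM(u))\,du=\frac{G_k}{G_{k-1}} .
\]
We choose $\alpha_{N+1}$ so that a vertex of an anchor leaf produces a port with probability $t$. Lemma \ref{lem:scales} gives $\alpha_1\leq D_1\lambda_1^2\lambda^{-7/2}$, then $\alpha_k\leq D_k\lambda_k^{-6/5}$ for $2\leq k\leq N$, and $\alpha_{N+1}\leq D_N\lambda_N^{-1}$. Hence these choices are possible, and
\begin{equation}\label{eq:alpha}
\alpha_k\leq\lambda_k^{-1/2}\qquad(1\leq k\leq N+1).
\end{equation}
The radii in generation $k$ are at most $L\lambda_k^{-7/3}$. So everything descending from a root vertex lies within distance $L/\lambda$ of that vertex.

The mean number of ports at a site is $\pi=\beta^2L^{-4}\chi(L)G_Nt$. Since $L=M_*\lambda_N^{10/3}$ and $M_*\geq1$, we have $\pi\ell^4\gtrsim\beta^2\lambda_N^{1/3}$ and $tG_N\ell^{-6.9}/\pi\lesssim\beta^{-2}\lambda_N^{20/3-6.9}$. Therefore
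\begin{equation}\label{eq:dense}
1+tG_N\ell^{-2.9}\leq D_N\lambda_N^{-0.2}\,\pi\ell^4 .
\end{equation}

A \emph{link} is a pair consisting of a port and a vertex of a probe leaf at the same site. It determines a lattice path from the seed of its anchor to the seed of its probe. This path follows the connectors along the two lines of descent. It crosses each cluster on these lines by a self-avoiding open path, chosen by a fixed translation-invariant rule, from the seed to the relevant vertex $y^*$, or to the port in the case of the probe leaf. Every link has \emph{weight}
\begin{equation}\label{eq:w}
w=(G_N\pi)^{-1}\leq\ell^4/G_N=4^{-N}M_*^4 .
\end{equation}
With this choice, the links descending from a given vertex of a probe root have mean total weight $1$.

\subsection*{Coupling with the conductances}

Carry out the construction in stages: roots, connectors of generation $1$, clusters of generation $1$, and so on up to the connectors of generation $N$; then anchor leaves; then port connectors; and last, probe leaves. Within a stage, use a fixed translation-invariant order. Let $\omega_e$ and $V_e$ be the answers to the first strong query and to the first weak query about $e$, or fresh variables if there is no such query. A finite set of edges can be affected by only finitely many trees, and each query is determined before its answer is drawn. So all the $\omega_e$ and $V_e$ are independent, with the laws of the answers.

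With further independent uniform variables $V_e'$ on $[0,1]$, put
\[
U_e=qV_e'\ \text{ if }\omega_e=1,\qquad U_e=V_e\ \text{ if }\omega_e=0 .
\]
The $U_e$ are i.i.d.\ uniform on $[0,1]$, and $U_e\leq V_e$. We use them to define $c(e)$.

An \emph{object} is a cluster or the connector of an attempt, successful or not. Each edge queried by an object has an endpoint in that object. Call a link \emph{clear} if none of its cluster paths or connectors shares a site with another object of the same or an earlier stage, with two exceptions. A connector may meet its parent cluster at $y^*$, and a cluster path may meet the connectors adjacent to it along the link. Those connectors have only strong answers equal to $1$. Hence, along a clear link, the weak edges have $V_e$ equal to the link's own answer $u$, so that
\begin{equation}\label{eq:weak}
c(e)\geq g(u)\geq mM(u)^4 ,
\end{equation}
and all other edges, which we call its strong edges, have $\omega_e=1$.

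\section{Estimates along a typical link}\label{sec:link}

Let $\P^*$ be the law of the forest with a distinguished link at the origin, biased by the number of links there. The expected weight of the links at a given site with a given translation-invariant property is $\beta L^{-4}\chi(L)$ times the $\P^*$-probability of that property.

Summing over lines of descent gives the following description of $\P^*$. On each of the two \emph{sides} of the link, anchor and probe, there is a \emph{spine} of clusters $K_0,\dots,K_N$, with seeds $o_k$ and marked vertices $y_k\in K_k$. They satisfy $o_k=y_{k-1}+b_ke_1$. The port is at $y_N+b_{N+1}e_1$ on the anchor side, and at $y_N$ on the probe side. Given their types, the $2N+2$ pairs $(K_k-o_k,y_k-o_k)$ are independent; each is a size-biased cluster with a uniformly chosen vertex. The descendants of the unmarked vertices, and the other trees, are generated as before.

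Throughout this section we condition on the types of the spine clusters. On a given side, let $M_k$ be the value of $M$ at the type of $K_k$, with $M_0=L$. Then $K_k$ has radius $\ell_k=\lambda_kM_k$. Let $\gamma_k$ be the path of the link in $K_k$.

The \emph{intensity} of a random multiset of sites is its mean multiplicity at each site. Write $F\preceq F'$ if $F\leq F'*\nu$ for some probability measure $\nu$. Suppose that two independent multisets have intensities $\preceq sH_a$ and $\preceq s'H_{a'}$, with $a+a'<11$. Then their mean number of coincidences is $\lesssim ss'$, even after an independent shift. The largest value of $a+a'$ below is $10.9$.

By (P1), the law of the \emph{step} $y_k-y_{k-1}$ is
\begin{equation}\label{eq:step}
\preceq D_k\,\ell_k^{-a}H_a\qquad(0<a\leq2).
\end{equation}
Off the spine, the mean offspring measure of a vertex of generation $k-1$ is $G_k/G_{k-1}$ times a mixture of such laws. It is also $\preceq\alpha_k\tau$. The tree-graph bound gives
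\begin{equation}\label{eq:cluster}
\P^*(y_k+z\in K_k)\leq\frac1{\chi(\ell_k)}\sum_{v\in\Lambda_{\ell_k}}\tau(v)\,(\tau*\tau)(z)\lesssim H_4(z),\qquad\E^*|K_k|\lesssim\ell_k^4 .
\end{equation}
Given one of $y_k$ and $y_k^*$, there are at most $b_{k+1}$ choices for the other. So BK gives
\begin{equation}\label{eq:path}
\P^*(o_k+z\in\gamma_k)\lesssim b_{k+1}H_2(z){\bf1}_{\{|z|\leq\ell_k\}},\qquad\P^*(y_k+z\in\gamma_k)\leq D_kH_2(z).
\end{equation}
For the probe leaf, whose path ends at $y_N$ itself, the last probability is $\lesssim H_2(z)$.

\begin{lemma}\label{lem:clear}
For every $\eta>0$, if $b$ is large, then $\beta$ is small, and then $\lambda$ is large, the distinguished link is clear with $\P^*$-probability at least $1-\eta$.
\end{lemma}

\begin{proof}
The \emph{neighbors} of a spine cluster are its parent, if any, and in the case of the probe leaf also the anchor's spine leaf. Say that two sets are \emph{close} at generation $k$ if their distance is at most $2b_{k+1}$. Every connector stays near the vertex that made the attempt, and each connector of the link ends on one of the paths $\gamma_k$. So the link is clear unless, for some side and some $k$, one of the following occurs.
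\begin{itemize}
\item[(a)] $\gamma_k$ meets a neighbor of $K_k$.
\item[(b)] $\gamma_k$ is close to an unmarked vertex of a neighbor of $K_k$, and that vertex makes an attempt.
\item[(c)] $\gamma_k$ is close to a cluster of generation at most $k$ other than $K_k$, its neighbors, and the probe's spine leaf.
\end{itemize}
By \eqref{eq:cluster} and \eqref{eq:path}, the events (a) have total probability $\lesssim\sum_{k\geq1}b_{k+1}H_6(b_ke_1)\lesssim b^{-4}$. Using also \eqref{eq:alpha}, event (b) has probability at most $D_k\lambda_k^{-1/2}$; it cannot occur for $k=0$.

For (c), first consider trees other than the two trees of the link. Their vertices of generation at most $k$ have intensity $\lesssim\beta L^{-2}G_k$, and $\E^*|\gamma_k|\lesssim b_{k+1}\ell_k^2$. Their contribution is $\lesssim b^{d+1}\beta$ for $k=0$, and at most $D_k\lambda_k^4(\ell_k/L)^2\leq D_k\lambda_k^{-2/3}$ for $k\geq1$.

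Next, for $i\leq j\leq k$ and a spine cluster $K_i$ on either side, consider the vertices of generation $j$ that leave the spine at $K_i$. These are the vertices of $K_i$ if $j=i$, and the descendants of its unmarked vertices if $j>i$. Seen from $y_i$, their intensity is $\lesssim H_4$ if $j=i$, and $\preceq D_j\alpha_jH_6$ if $j=i+1$. If $j\geq i+2$, apply \eqref{eq:step} with $a=2$ to the last step and with $a=0.9$ to the previous one. The intensity is then $\preceq D_jG_j\lambda_j^{-2}\lambda_{j-1}^{-0.9}H_{6.9}$. Since $\lambda_{j-1}\geq\lambda_j^{4/5}$, in all three cases it is
\begin{equation}\label{eq:family}
\preceq D_k\lambda_k^{1.3}H_{6.9}.
\end{equation}

Suppose that $K_i$ is on the same side as $\gamma_k$. If $i=k-1$, only $j=k$ counts in (c), and it contributes at most $D_k\alpha_k$. If $i\leq k-2$, the displacement $o_k-y_i$ includes the step of generation $k-1$. This step is independent of the family seen from $y_i$ and of $\gamma_k-o_k$. By \eqref{eq:step} with $a=2$, \eqref{eq:path} and \eqref{eq:family}, the contribution is at most $D_k\lambda_k^{1.3}\lambda_{k-1}^{-2}\leq D_k\lambda_k^{-0.3}$.

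Suppose that $K_i$ is on the other side. The case $i=k=N$ is excluded in (c). So the displacement between the two marked vertices includes an independent step of generation $N$. By the second bound in \eqref{eq:path}, the contribution is at most $D_k\lambda_k^{1.3}\lambda_N^{-2}$.

Summing over $i,j,k$, the probability that the link is not clear is $\lesssim b^{-4}+b^{d+1}\beta+\lambda^{-0.1}$.
\end{proof}

For a cluster $K$, let $W(K)$ be the total weight of the links having $K$ on one of their two lines of descent. A \emph{twin} of the distinguished link is a link with the same anchor and the same probe; the link is its own twin.

\begin{lemma}\label{lem:load}
For large $\lambda$, on both sides and for all $0\leq k\leq N$,
\begin{equation}\label{eq:load}
\E^*[W(K_k)]\lesssim\beta^{-1}4^{-k}M_k^4 .
\end{equation}
Moreover, under $\P$, the root $K$ of a probe with a given seed satisfies
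\begin{equation}\label{eq:var}
\E\big[(W(K)-|K|)^2\big]\lesssim\lambda^{-0.1}L^6 .
\end{equation}
\end{lemma}

\begin{proof}
On a given side, let $F_i$ be the intensity, seen from $y_N$, of the vertices of generation $N$ that leave the spine at $K_i$. By \eqref{eq:cluster}, its total mass is $\lesssim Z_i$, where
\[
Z_i=\ell_i^4G_N/G_i=4^{-i}M_i^4G_N .
\]
As $M_i$ is nonincreasing in $i$, we have $\sum_{i\geq k}Z_i\lesssim Z_k$. Also $F_N\lesssim H_4$ and $Z_N=\ell^4$. For $i<N$, the intensity $F_i$ is $G_N/G_i$ times the convolution of the intensity of $K_i-y_i$ with laws of steps. Two of these steps are of generation $N$, one on the spine and one off it. Using either the second or the first bound in \eqref{eq:cluster}, we obtain from \eqref{eq:step}
\begin{align}
F_i&\preceq D_NZ_i\ell^{-4}H_4&&(i\leq N),\label{eq:F1}\\
F_i&\preceq D_NG_N\ell^{-a}H_{4+a}&&(i<N,\ a\in\{2.9,\,4\}).\label{eq:F2}
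\end{align}
In particular, $\sum_iF_i\preceq D_N(1+G_N\ell^{-2.9})H_{6.9}$. The ports of the anchor are the distinguished port and further ports; those leaving the spine at $K_i$ have intensity $\preceq tF_i$.

Consider the twins that leave the probe spine at $K_i$. Use \eqref{eq:F1} on the probe side and the bound on $\sum F_i$ on the anchor side. By \eqref{eq:dense}, their mean number is at most
\begin{equation}\label{eq:twins}
D_NZ_i\ell^{-4}(1+tG_N\ell^{-2.9})\leq\lambda^{-0.1}\pi Z_i .
\end{equation}
The links that leave the probe spine at $K_i$ and use another anchor have mean number $\lesssim\pi Z_i$. Summing over $i\geq k$ and multiplying by $w$ proves \eqref{eq:load} on the probe side.

With the sides exchanged, \eqref{eq:twins} also bounds the twins whose port leaves the anchor spine at $K_i$ and is not the distinguished port. By \eqref{eq:F2} with $a=4$, the twins at the distinguished port have mean number at most $D_N(1+G_N\ell^{-4})\leq D_N\leq\pi Z_N$. The mean number of ports descending from $K_k$ is $\lesssim1+tZ_k\lesssim tZ_k$, and the leaf vertices of other probes have intensity at most $\pi/(\beta t)$. This proves \eqref{eq:load} on the anchor side.

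For \eqref{eq:var}, note that $\E[W(K)\mid K]=|K|$, and expand $W(K)^2$ as a sum over pairs of links. Pairs with different anchors that descend from different vertices of $K$ contribute at most $\E|K|^2$. The remaining pairs are twins, or have different anchors and separate in some generation $i\geq1$ of the probe. By the bounds above, they contribute $\lesssim\chi(L)(\lambda^{-0.1}L^4+\sup M^4)\lesssim\lambda^{-0.1}L^6$.
\end{proof}

Call a link \emph{retained} if it is clear and $W(K_k)\leq\beta^{-2}2^{-k}M_k^4$ for every cluster on its two lines of descent. By \eqref{eq:load} and Markov's inequality, the second condition fails with $\P^*$-probability $\lesssim\beta$. With Lemma \ref{lem:clear}, for any $\eta>0$ we can therefore arrange that
\begin{equation}\label{eq:retained}
\P^*(\text{the link is not retained})\leq2\eta .
\end{equation}

\section{Lower bound on the conductance}\label{sec:lower}

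Let $r=\lfloor L/16\rfloor$, and define the blocks $Q_v=4rv+\Lambda_r$ for $v\in\Z^d$. Fix the blocks $Q,Q'$ of two adjacent indices. A pair $(\cA,\cA')$ of disjoint sets of anchors is a \emph{split} if $\cA$ owns at least half of the ports in $Q$, and $\cA'$ owns at least half of the ports in $Q'$. For a probe, let $W_\cA$ be the weight of its links to ports of $\cA$ in $Q$. Define $W_{\cA'}$ in the same way with $\cA'$ and $Q'$.

\begin{lemma}\label{lem:mix}
For each $\delta>0$ there are $a_1,\beta_0>0$, depending only on $\delta$ and $d$, with the following property. For any $b$, any $\beta\leq\beta_0$ and all large $\lambda$, with probability at least $1-\delta$, both blocks contain ports and every split satisfies
\[
\sum_{\rm probes}W_\cA\wedge W_{\cA'}\geq a_1\beta L^{d-2}.
\]
\end{lemma}

\begin{proof}
We will choose a small $a$ and then a large $T$, depending on $\delta$ and $d$. An anchor is \emph{big} if its root has at least $aL^4$ vertices. Let $\widehat Q,\widehat Q'$ be the $(L/\lambda)$-neighborhoods of $Q,Q'$. They are at distance at least $L/10$ from each other. Let $\Lambda$ be the box of radius $8r$ centered midway between the blocks. For $q$-percolation in $\Lambda$, let $s(y,y')$ be the probability that $y$ and $y'$ lie in a common cluster with fewer than $aL^4$ vertices. By (P3), $\sum_{y'}s(y,y')\lesssim\sqrt aL^2$.

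Let $\Gamma(y,y')$ be the sum over $o$ of the probability that a root with seed $o$ contains both $y$ and $y'$. The tree-graph bound gives $\Gamma(y,y')\lesssim L^2H_4(y-y')$. Since $\Lambda\subset o+\Lambda_L$ for every $o\in\Lambda$, Lemma \ref{lem:near} gives a constant $a_2=a_2(d)>0$ with
\begin{equation}\label{eq:Gamma}
\Gamma(y,y')\geq aL^4\big(a_2L^{2-d}-s(y,y')\big)\qquad(y\in\widehat Q,\ y'\in\widehat Q').
\end{equation}

Given all the anchors, let $\varphi(y)$ be the expected weight of the links descending from a vertex of a probe root at site $y$. Then $\E\varphi(y)=1$, and each port contributes $1/\pi$ to $\sum_y\varphi(y)$. Ports that contribute to $y\in\widehat Q$ and to $y'\in\widehat Q'$ descend from root vertices at distance at least $L/20$. Distinguishing whether these belong to the same anchor, we get
\[
\E[\varphi(y)\varphi(y')]-1\lesssim\beta^2L^{-4}L^{6-d}(G_Nt/\pi)^2\lesssim\beta^{-2}L^{6-d}\leq1,
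\]
where we used $L\geq\lambda^6$.

We claim that, with probability at least $1-\delta/2$, the anchors have the following properties.
\begin{itemize}
\item[(1)] Each of the two blocks contains at least $\pi|Q|/2$ ports, and at most $\pi|Q|/8$ of them belong to anchors that are not big.
\item[(2)] The number of big anchors with a port in $Q\cup Q'$ is $\lesssim(a\delta)^{-1}\beta^2L^{d-6}$.
\item[(3)] $\sum_{y\in\widehat Q,\,y'\in\widehat Q'}\varphi(y)\varphi(y')s(y,y')\lesssim\delta^{-1}\sqrt a\,L^{d+2}$.
\item[(4)] Summing over the roots $K$ of probes with seed within distance $2L$ of $Q$,
\[
\E\Big[\sum_KW(K)^2{\bf1}_{\{W(K)>TL^4\}}\,\Big|\,\text{anchors}\Big]\lesssim\delta^{-1}(T^{-1}+\lambda^{-0.1})\beta L^{d+2}.
\]
\end{itemize}
Indeed, we saw in the proof of Lemma \ref{lem:load} that the anchor of a typical port has on average $\lesssim tG_NL^4$ ports. As anchors are independent, the variance of the number of ports in $Q$, divided by its squared mean $(\pi|Q|)^2$, is $\lesssim\beta^{-2}L^{6-d}$. By (P3), the anchor of a typical port fails to be big with probability $\lesssim\sqrt a$. Chebyshev's and Markov's inequalities give (1). Properties (2)--(4) follow from Markov's inequality. For (4) we use \eqref{eq:var}, the tree-graph bound $\E|K|^3\lesssim L^{10}$, and
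\[
W(K)^2{\bf1}_{\{W(K)>TL^4\}}\leq4|K|^2{\bf1}_{\{|K|>TL^4/2\}}+4(W(K)-|K|)^2 .
\]

Condition on anchors satisfying (1)--(4). Given a split, keep in $\cA$ and $\cA'$ only the anchors counted in (2). This can only decrease the sum to be estimated. Let $\varphi_\cA,\varphi_{\cA'}\leq\varphi$ be the contributions of their ports in $Q$ and in $Q'$, respectively. These functions are supported in $\widehat Q$ and $\widehat Q'$, and by (1) each has sum at least $|Q|/8$. By \eqref{eq:Gamma} and (3), for small $a$,
\[
\E\sum_{\rm probes}W_\cA W_{\cA'}=\beta L^{-4}\sum_{y,y'}\Gamma(y,y')\varphi_\cA(y)\varphi_{\cA'}(y')\gtrsim a\beta L^{d+2}.
\]
Put $X=W_\cA\wedge W_{\cA'}\wedge TL^4$. If $W(K)\leq TL^4$, then $W_\cA W_{\cA'}\leq TL^4X$. For large $T$ and $\lambda$, (4) therefore gives
\[
\E\sum_{\rm probes}X\geq2a_1\beta L^{d-2},\qquad a_1\asymp a/T .
\]
The contributions of the different seed sites are independent and bounded by $TL^4$. By Chernoff's bound, $\sum X<a_1\beta L^{d-2}$ has probability at most $\exp(-a_1\beta L^{d-6}/(4T))$. By (2), the logarithm of the number of reduced pairs $(\cA,\cA')$ is $\lesssim(a\delta)^{-1}\beta^2L^{d-6}$. For small $\beta$ and large $\lambda$, a union bound completes the proof.
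\end{proof}

\noindent{\it Proof of Proposition \ref{prop:scale}.}
Let $f$ be a real function on the sites. Assign to each anchor and each probe the value of $f$ at its seed, and to each port the value of its anchor. Let $F(Q)$ be the lower median of the values of the ports in $Q$. For a link, let $\Delta f$ be the difference between the values of its anchor and its probe. Call a pair $Q,Q'$ of adjacent blocks \emph{good} if both contain ports and, for every $f$,
\begin{equation}\label{eq:good}
\sum_{\text{retained links with port in }Q\cup Q'}w\,|\Delta f|\geq\tfrac12a_1\beta L^{d-2}\,|F(Q)-F(Q')| .
\end{equation}

Suppose that $F(Q)>F(Q')$; the other case is symmetric. The anchors with value at least $F(Q)$ and those with value at most $F(Q')$ form a split. If all links were retained, each probe would contribute at least $(W_\cA\wedge W_{\cA'})(F(Q)-F(Q'))$ to the left side of \eqref{eq:good}, whatever its own value. Discarding links lowers $\sum W_\cA\wedge W_{\cA'}$ by at most their total weight. By \eqref{eq:retained}, the discarded links with port in $Q\cup Q'$ have expected weight $\lesssim\eta\beta L^{d-2}$. Take $\eta$ to be a small multiple of $\delta a_1$. Then Lemma \ref{lem:mix} and Markov's inequality show that a pair is good with probability at least $1-2\delta$.

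Whether a pair is good depends only on the trees with seeds within distance $10L$ of it. By \cite{LSS}, for a suitable $\delta=\delta(d)$, the good pairs dominate a Bernoulli bond percolation of parameter $3/4$ on the lattice of blocks. We now fix $\delta,\eta,b,\beta,\lambda,\kappa_1$, in this order, and absorb them into $\lesssim$. Thus $L\asymp\eps^{-1/2}$ and $m\asymp x\eps^2$.

Extend a potential $f$ to the tube $\Z\times\{0,\dots,n\}^{d-1}$ by $0$ on the left and $1$ on the right. Use the blocks at distance at least $5L$ from the lateral boundary, with first coordinate between $-6L$ and $n+6L$. Their links lie in the tube, and $F=0$ on the leftmost blocks while $F=1$ on the rightmost ones. In supercritical planar percolation, a nearly square rectangle has a number of edge-disjoint crossings proportional to its side, except with exponentially small probability \cite[Lemma 11.22]{Grimmett}. Apply this in parallel planes. With probability tending to $1$, there are $\gtrsim(n/L)^{d-1}$ edge-disjoint left-right paths of good pairs. Summing \eqref{eq:good} along them gives
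\begin{equation}\label{eq:global}
\sum_{\text{retained links in the tube}}w\,|\Delta f|\gtrsim n^{d-1}/L .
\end{equation}

Let $\theta_0(e)$ be $mL$ times the weight of the retained links that use $e$ as a strong edge, counted with multiplicity. For $1\leq k\leq N+1$, let $\theta_k(e)$ be $mL$ times the weight of those that use $e$ as a weak edge of generation $k$. Put $\theta_k=0$ for $k>N+1$. Since $\nabla f$ vanishes on the edges of the tube outside $B_n$, \eqref{eq:global} and the triangle inequality give \eqref{eq:t1}.

In a given generation, clear links use a given edge through at most one cluster and at most one connector. Also, each port belongs to at most one clear link. By the definition of retained links, \eqref{eq:w} and \eqref{eq:weak},
\[
\theta_0(e)\lesssim mL^5,\qquad\theta_k(e)\lesssim2^{-k}L\,c(e)\quad(k\geq1).
\]
The links at a site have mean weight $\lesssim L^{-2}$, and by \eqref{eq:path} a typical link has mean length $\lesssim L^2$. Hence $\E\theta_0(e)\lesssim mL$, and $\E\theta_k(e)\lesssim m/L$ for $k\geq1$. Where $\theta_0(e)>0$ we have $c(e)=g(qV_e')$, and $V_e'$ is independent of the forest. So \eqref{eq:q} yields
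\[
\E\big[\theta_0(e)^2/c(e)\big]\lesssim m^2L^6\,\Psi(x)/x\asymp x\eps\Psi(x).
\]
All these fields are stationary and have finite range of dependence. The ergodic theorem gives \eqref{eq:t2} and \eqref{eq:t3}. \hfill$\Box$

\section{The classical families}\label{sec:examples}

By \eqref{eq:ratio}, if $\Phi(y)\asymp\Psi(y)$, then $x_*\asymp y$ and $\I\asymp\int_0^y\Phi^2$. So it is enough to locate $x_*$ up to a constant.

\medskip
\noindent{\it Proof of Corollary \ref{cor:two}.}
Let $\eps=|p-p_c|$ and $h\leq x\leq1$. If $p\geq p_c$, then $\Phi(x)\asymp\eps+\sqrt{h/x}$ and $\Psi(x)\asymp x$. Thus $x_*\asymp\eps+h^{1/3}$ and $\I\asymp\eps^3+h\log(1/h)$. This has the stated order, because $h\log(\eps^3/h)\leq\eps^3$. If $p<p_c$, then $\Phi(x)\asymp\sqrt{h/x}$ and $\Psi(x)\asymp\eps+x$. Thus $x_*\asymp(h\eps^{-2})\wedge h^{1/3}$ and $\I\asymp h\log(x_*/h)$, which again has the stated order. In the superconducting case, $\Phi(x)\asymp x^{-1/2}$ and $\Psi(x)=\eps$ for $x\geq1$. So $x_*\asymp\eps^{-2}$ and $\I\asymp\log(1/\eps)$. \hfill$\Box$

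\medskip
\noindent{\it Proof of Corollary \ref{cor:ahl}.}
At $y=e^{-sp_c}$ we have $\Phi(y)\asymp\Psi(y)\asymp1/s$. For $x\leq y$ we have $1/s\lesssim\Phi(x)\lesssim(1+\log(y/x))/s$. Hence $\I\asymp y/s^2$. \hfill$\Box$

\medskip
\noindent{\it Proof of Corollary \ref{cor:ks}.}
Here $g(u)=(1-u/(p_c+\eps))_+^{1/\gamma}$. Put $R=\int_0^{p_c}du/g(u)$, so that $R\gtrsim\eps/g(p_c)$. For $x\leq g(p_c)$ we have $\Phi(x)\asymp\eps$ and $\Psi(x)=Rx$. Therefore $x_*\asymp\eps/R$ and $\I\asymp\eps^3/R$. Finally, $R$ has order $1$, $\log(1/\eps)$ or $\eps^{1-1/\gamma}$, according as $\gamma>1$, $\gamma=1$ or $\gamma<1$. \hfill$\Box$

\end{document}
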